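\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\End}{End}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Qlbar}{\overline{\bbQ}_l}

\title{Modularity of elliptic curves over $\bbQ_\infty$\\ without Iwasawa theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a simpler proof of Thorne's theorem on the modularity of elliptic curves over the cyclotomic $\bbZ_p$-extensions of $\bbQ$. It adapts a recent prime switch of OpenAI, and applies to every totally real field.
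\end{abstract}

\section{Introduction}

This note gives a new proof of the main result of \cite{Tho19}:

\begin{theorem}[Thorne]\label{thm_main}
For every prime $p$ and every finite layer $F$ of the cyclotomic $\bbZ_p$-extension of $\bbQ$, all elliptic curves over $F$ are modular.
\end{theorem}

Here an elliptic curve over a totally real field is called modular if its $L$-function is that of a cuspidal Hilbert eigenform of parallel weight 2.

The case $F=\bbQ$ was settled in \cite{Wil95}, \cite{TW95}, \cite{BCDT01}, and Freitas, Le Hung and Siksek treated real quadratic fields \cite{FLHS15}. In these works the curves that escape the available lifting theorems are located as points on modular curves. Thorne proceeds in the same way. His lifting theorem for residually dihedral representations \cite{Tho16} leaves two modular curves of genus 1, and he proves that they gain no points in the tower. For this he treats separately the prime $2$, the ordinary primes, the supersingular primes and the bad primes, using results of Greenberg, Kato, Kurihara and Skinner and a machine computation of a $2$-adic Galois image. For $p\notin\{3,5,7\}$ there is a second proof, due to Yoshikawa \cite{Yos16}, which combines \cite{Tho16} with the lifting theorems of Skinner and Wiles.

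We use none of this Iwasawa theory, no computation, and no lifting theorem for representations with small residual image. Instead we join the given curve $E$ to another elliptic curve $A_3$ by three congruences between abelian varieties with real multiplication:
\begin{equation}\label{eqn_chain}
A_3 \overset{\bmod q}{\longleftrightarrow} A_{3q} \overset{\bmod 3}{\longleftrightarrow} A_q \overset{\bmod q}{\longleftrightarrow} A_1\sim E,
\end{equation}
where $q$ is a large prime. The first three varieties move in a family with irreducible residual monodromy. For a general member, $A_3$ is therefore modular by Wiles' 3--5 switch, and the standard lifting theorem carries modularity along the chain. These two results and cyclic base change are already inputs to \cite{Tho19}. Beyond them we need only classical results, chiefly Serre's open image theorem and Hilbert's irreducibility theorem. The prime $p$ plays no role, and the conclusion holds for all totally real $F$ (Theorem \ref{thm_totally_real}).

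The chain \eqref{eqn_chain} is due to OpenAI \cite{OAI26}, who used it to prove modularity over imaginary quadratic fields. The family of curves below, and the basis and the two matrices in Lemma \ref{lem_monodromy}, are also found there. Related curves appear earlier in \cite{TTV91} and \cite{Ell01}, and congruences of this kind in \cite{Dar00}. We make two changes. First, we replace the group ring of the cover by its subring of inversion-invariant elements, which keeps the whole chain over a totally real field. The lifting theorem then needs no matching of local behaviour and no genericity hypothesis, so the local analysis and the simultaneous specialization of conjugate families in \cite{OAI26} are not needed. Second, we compute the monodromy on a single smooth fibre, without degenerations or semistable models. No result of \cite{OAI26} is assumed.

\section{The proof}

Throughout, $G_K$ is the absolute Galois group of a field $K$, and $\zeta_n$ is a primitive $n$th root of unity. Let $K$ be a totally real number field. An abelian variety $A/K$ has \emph{real multiplication} by a totally real field $L$ if $L\subset\End_K(A)\otimes\bbQ$ and $[L:\bbQ]=\dim A$. Each prime $l$ and embedding $\tau:L\to\Qlbar$ then cut out of the Tate module a representation
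\[ \rho_{A,\tau}:G_K\to\GL_2(\Qlbar). \]
Its determinant is the cyclotomic character, and its trace of Frobenius at almost every place $v$ is $\tau(a_v)$, with $a_v\in L$ independent of $l$ and $\tau$ \cite{Rib76}. We write $\rhobar_{A,\tau}$ for its semisimplified reduction over $\overline{\bbF}_l$, and we write $l$ in place of $\tau$ when $L=\bbQ$.

We call $A$ \emph{modular} if, under some embedding $L\to\bbC$, almost all the $a_v$ are the Hecke eigenvalues of a cuspidal Hilbert eigenform of parallel weight 2. Thus $A$ is modular if and only if one $\rho_{A,\tau}$ is modular, and then all of them are. For elliptic curves this agrees with the previous definition, by local-global compatibility.

\begin{theorem}\label{thm_lifting}
Let $A$ be an abelian variety with real multiplication over a totally real field $K$. Each of the following conditions implies that $A$ is modular.
\begin{enumerate}
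\item For some prime $l\notin\{2,5\}$ and some $\tau:L\to\Qlbar$, the representation $\rhobar_{A,\tau}$ is modular and is irreducible on $G_{K(\zeta_l)}$.
\item $A$ is an elliptic curve and $\rhobar_{A,5}$ is irreducible (over $\overline{\bbF}_5$) on $G_{K(\zeta_5)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The representation $\rho_{A,\tau}$ is finitely ramified, has cyclotomic determinant, and is potentially semistable above $l$ with Hodge--Tate weights $\{0,1\}$ at every embedding. So (1) is a case of the lifting theorem of Kisin, Gee and Barnet-Lamb--Gee--Geraghty, in the form \cite[Th\'eor\`eme 3.2.2]{BD14}. The local data in that statement are taken to be those of $\rho_{A,\tau}$ itself, as in \cite[\S 2]{FLHS15}. Part (2) is \cite[Theorem 3]{FLHS15}, which comes from the same lifting theorem, Langlands--Tunnell and the 3--5 switch.
\end{proof}

We next construct the curves. Fix a totally real field $F$, an elliptic curve $E:y^2=g(x)$ with $g\in F[x]$ a monic cubic, and a prime $q\geq7$. Put $N=3q$ and $U=E-E[2N]$. For $Q\in U$, Abel's theorem gives a unique function $f_Q$ on $E$ with
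\[ \operatorname{div}f_Q=(NQ)-(-NQ)-N(Q)+N(-Q),\qquad f_Q(O)=1. \]
Let $C_Q$ be the smooth projective curve with equation $z^N=f_Q(X)$, $X\in E$. The cover $C_Q\to E$ is totally ramified over the two points $\pm NQ$ and unramified elsewhere, so $C_Q$ is geometrically connected of genus $N$.

These curves form a smooth proper family over $U$, defined over $F$. Indeed, taking $Q$ generic gives a function $f$ on $E\times U$, whose divisor contains no fibre because $f=1$ along $O\times U$. Locally $f$ is an $N$th power times either a unit or $t^{\pm1}$, where $t$ is an equation for one of the disjoint sections $X=\pm NQ$. The normalization of $E\times U$ in $z^N=f$ is thus obtained locally by extracting an $N$th root of a unit or of $t$, and is smooth over $U$.

Uniqueness gives $f_Q(-X)=f_Q(X)^{-1}$. So over $F(\zeta_N)$ the family has automorphisms
\[ u(X,z)=(X,\zeta_Nz),\qquad \sigma(X,z)=(-X,z^{-1}), \]
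with $\sigma u\sigma=u^{-1}$. Let $R$ be the subring of the group ring $\bbZ[u]/(u^N-1)$ fixed by $u\mapsto u^{-1}$. It acts on the relative Jacobian $J\to U$ and commutes with $\sigma$. The involution $\sigma$ is defined over $F$. The action of $R$ is defined over the totally real field
\[ k=F(\zeta_N+\zeta_N^{-1}), \]
since each element of $G_k$ sends $u$ to $u^{\pm1}$. A superscript minus will denote the part of a module on which $\sigma=-1$. Fix an embedding $\overline F\to\bbC$ with $\zeta_N\mapsto e^{2\pi i/N}$.

\begin{lemma}\label{lem_monodromy}
For a suitable $Q_0\in U(\bbC)$, the $R$-module $H_1(C_{Q_0},\bbZ)^-$ is free on two classes $\alpha,\beta$ which project to a basis of $H_1(E,\bbZ)$. In the basis $\alpha,\beta$, the image of $\pi_1(U(\bbC),Q_0)$ contains
\[ \begin{pmatrix}1&c\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad\text{where } c=2-u-u^{-1}. \]
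\end{lemma}

\begin{proof}
Write $E(\bbC)=\bbC/\Lambda\cong\bbR^2/\bbZ^2$, and let $a$ and $b$ be the horizontal and vertical circles through $(\frac12,\frac12)$. If $\theta$ is the Weierstrass sigma function of $\Lambda$, then
\[ f_Q(X)=\frac{\theta(X-NQ)\,\theta(X+Q)^N}{\theta(X+NQ)\,\theta(X-Q)^N}; \]
the right side equals 1 at $X=0$ because $\theta$ and $N$ are odd. Hence $f_Q\to1$ uniformly on $a\cup b$ as $Q\to0$. Choose $0<\epsilon<\frac14$ so small that $|f_{Q_0}-1|<1$ on $a\cup b$, where $Q_0=(\epsilon/N,\epsilon/N)$. Put $P_0=NQ_0=(\epsilon,\epsilon)$.

The principal $N$th root of $f_{Q_0}$ lifts $a\cup b$ to $C_{Q_0}$. Let $\alpha,\beta$ be the resulting lifts of $a,b$. This root is inverted by $X\mapsto-X$, which reverses both $a$ and $b$, so $\sigma\alpha=-\alpha$ and $\sigma\beta=-\beta$. The $N$ sets $u^i(\alpha\cup\beta)$ are disjoint, and each consists of two circles crossing once. The $2N$ classes $u^i\alpha,u^i\beta$ therefore have unimodular intersection matrix. As the genus is $N$, they are a basis of $H_1(C_{Q_0},\bbZ)$. Since $\sigma u^i=u^{-i}\sigma$, the minus part is $R\alpha\oplus R\beta$.

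Now let $D\subset E(\bbC)$ be a thin closed elliptical disc, centred at the 2-torsion point $(\frac12,0)$, around the segment from $P_0=(\epsilon,\epsilon)$ to $-P_0=(1-\epsilon,-\epsilon)$. It is stable under $-1$, misses $a$, and contains no other 2-torsion point. The circle $b$ cuts it into two halves, each containing one of the branch points $\pm P_0$. The monodromies of the cover around these points are $u$ and $u^{-1}$, so $\partial D$ has $N$ closed lifts. Such a lift misses every $u^i\alpha$. It meets the preimage of $b$ twice, with opposite signs. The two crossings lie on consecutive circles $u^i\beta$ and $u^{i+1}\beta$, because each half of $D$ contains exactly one branch point. These intersection numbers show that the classes of the lifts are, up to sign,
\[ \delta_i=u^i(1-u)\alpha\qquad(i\in\bbZ/N\bbZ). \]

Identify $D$ affinely with a round disc. For $0\leq t\leq1$, let $h_t$ be the homeomorphism of $E(\bbC)$ which rotates a slightly smaller concentric disc containing $\pm P_0$ through the angle $2\pi t$, the angle tapering to zero at $\partial D$, and which is the identity outside $D$. It commutes with $-1$. The loop $h_t(P_0)$ avoids $E[2]$ and stays in the disc $D$, so it equals $NQ_t$ for a loop $Q_t$ in $U(\bbC)$ based at $Q_0$. By homotopy lifting, the $h_t$ lift to a continuous family of homeomorphisms $C_{Q_0}\to C_{Q_t}$ preserving the point $(O,1)$. At $t=1$ we obtain the monodromy of the loop.

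As $h_1$ is a Dehn twist about $\partial D$, this monodromy is the product of the Dehn twists about the $N$ lifts of $\partial D$. It acts on homology by $\gamma\mapsto\gamma\pm\sum_i(\gamma\cdot\delta_i)\delta_i$. So it fixes $\alpha$, and sends $\beta$ to
\[ \beta\pm(\delta_0-\delta_{-1})=\beta\pm c\alpha. \]
Reversing the loop if necessary, we obtain the first matrix. Exchanging the two coordinates, which does not move $Q_0$, gives the second.
\end{proof}

Specializing the family produces the varieties in \eqref{eqn_chain}.

\begin{proposition}\label{prop_chain}
There are a finite, totally real, abelian extension $K/F$ and abelian varieties $A_n/K$ for $n\mid N$, with real multiplication by $L_n=\bbQ(\zeta_n+\zeta_n^{-1})$, such that:
\begin{enumerate}
\item $A_1$ is isogenous to $E$ over $K$.
\item If $l$ is prime and $nl\mid N$, then $\rhobar_{A_n,\tau}\cong\rhobar_{A_{nl},\tau'}$ for some embeddings $\tau,\tau'$ into $\Qlbar$.
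\item If $n>1$, $l\in\{3,5,q\}$ and $l\nmid n$, then $\rhobar_{A_n,\tau}$ is irreducible on $G_{K(\zeta_l)}$ for every $\tau:L_n\to\Qlbar$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $k'=F(\zeta_{5N})$. By Lemma \ref{lem_monodromy}, the \'etale fundamental group of $U_{k'}$ acts on $J[5N]^-$ through a subgroup $\Gamma\subset\GL_2(R/5NR)$ containing the two matrices of the lemma. Let $W\to U_{k'}$ be the corresponding connected Galois cover. By Hilbert's irreducibility theorem \cite[Chapter 3]{Ser08}, there are arbitrarily large positive integers $x_0$ over which the map $x:W\to\mathbb A^1_{k'}$ has irreducible fibre. Take one so large that $g(x_0)$ is totally positive and $Q=(x_0,\sqrt{g(x_0)})$ lies in $U$. Then $K=k(\sqrt{g(x_0)})$ is totally real and abelian over $F$. The fibre of $W$ over $Q$ is connected, so $G_{K(\zeta_{5N})}$ acts on $J_Q[5N]^-$ through all of $\Gamma$.

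The ring $R$ acts over $K$ on the abelian variety $B=(1-\sigma)J_Q$, and $H_1(B,\bbQ)$ is free of rank 2 over $R\otimes\bbQ=\prod_{n\mid N}L_n$. The idempotents of this product split $B$, up to isogeny, into factors $A_n$ with real multiplication by $L_n$. The map $B\to E$ induced by $C_Q\to E$ is surjective by the lemma. It kills the factors with $n>1$, because $C_Q\to E$ is invariant under $u$. This proves (1).

For each odd prime $l$, the action on $(T_lJ_Q)^-$ is a homomorphism
\[ \rho:G_K\to\GL_2(R\otimes\bbZ_l). \]
For $\xi\in\Qlbar^\times$ of order $n\mid N$, let $\rho_\xi$ be obtained from $\rho$ by the substitution $u\mapsto\xi$. By construction $\rho_\xi\cong\rho_{A_n,\tau}$, where $\tau(\zeta_n+\zeta_n^{-1})=\xi+\xi^{-1}$, and every $\tau$ arises in this way. The reduction of $\rho_\xi$ depends only on the image $\overline\xi\in\overline{\bbF}_l$ of $\xi$. If $nl\mid N$, then $\xi\zeta_l$ has order $nl$ and the same image as $\xi$. This proves (2).

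In the situation of (3) we have $\overline\xi\neq1$, so $c$ maps to $(1-\overline\xi)(1-\overline\xi^{-1})\neq0$. The image of $G_{K(\zeta_{5N})}$ under the reduction of $\rho_\xi$ then contains non-trivial upper and lower triangular unipotent matrices. These have no common eigenvector, which proves (3).
\end{proof}

The layers of a cyclotomic $\bbZ_p$-extension of $\bbQ$ are totally real, so Theorem \ref{thm_main} is contained in our last result.

\begin{theorem}\label{thm_totally_real}
Every elliptic curve $E$ over a totally real number field $F$ is modular.
\end{theorem}

\begin{proof}
If $E$ has complex multiplication over $\overline F$, its $L$-function is that of a Hecke character of a CM quadratic extension of $F$, and $E$ is modular by automorphic induction \cite[\S 12]{JL70}. Otherwise, by Serre's theorem \cite{Ser72}, there is a prime $q\geq7$ such that $G_F$ acts on $E[q]$ through all of $\GL_2(\bbF_q)$. Take $K$ and the $A_n$ as in Proposition \ref{prop_chain}. Since $K(\zeta_q)/F$ is abelian, the image of $G_{K(\zeta_q)}$ contains the commutator subgroup $\SL_2(\bbF_q)$. Hence $\rhobar_{A_1,q}\cong\rhobar_{E,q}|_{G_K}$ is irreducible on $G_{K(\zeta_q)}$.

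Since $L_3=\bbQ$, the variety $A_3$ is an elliptic curve. It is modular by Theorem \ref{thm_lifting}(2) and Proposition \ref{prop_chain}(3) with $(n,l)=(3,5)$. Now apply Theorem \ref{thm_lifting}(1) to the congruences of Proposition \ref{prop_chain}(2) for
\[ (n,l)=(3,q),\quad(q,3),\quad(1,q), \]
in that order. The irreducibility hypothesis holds by Proposition \ref{prop_chain}(3) in the first two cases, and by the previous paragraph in the third. We find successively that $A_{3q}$, $A_q$ and $A_1$ are modular. Thus $E$ is modular over $K$.

Finally, we descend from $K$ to $F$ in cyclic steps $K'/F'$ of prime degree. Suppose that $E$ is modular over $K'$. Its automorphic representation is Galois invariant by strong multiplicity one, so it is the base change of a cuspidal representation $\pi$ over $F'$ \cite{Lan80}, again of parallel weight 2. The $q$-adic representations of $\pi$ and of $E$ agree on $G_{K'}$, where they are irreducible. They therefore differ by a character of $\mathrm{Gal}(K'/F')$, and twisting $\pi$ by this character shows that $E$ is modular over $F'$.
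\end{proof}

\end{document}
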